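\documentclass[11pt]{amsart}
\usepackage{lmodern}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.15in]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\newcommand{\BP}{\mathbb{P}}
\newcommand{\BQ}{\mathbb{Q}}
\newcommand{\BZ}{\mathbb{Z}}
\newcommand{\BD}{\mathbb{D}}
\newcommand{\BF}{\mathbb{F}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\CO}{\mathcal{O}}
\newcommand{\FX}{\mathfrak{X}}
\newcommand{\bc}{\mathbf{c}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\pt}{\mathrm{pt}}
\newcommand{\ch}{\mathrm{ch}}
\newcommand{\vir}{\mathrm{vir}}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\Fl}{\mathrm{Fl}}
\newcommand{\ff}{\mathsf{f}}
\newcommand{\sT}{\mathsf{T}}
\newcommand{\sC}{\mathsf{C}}
\newcommand{\saw}[1]{\Big(\!\!\Big(#1\Big)\!\!\Big)}
\DeclareMathOperator{\Res}{Res}
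\DeclareMathOperator{\Av}{Av}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Ext}{Ext}

\begin{document}

\title[Perverse filtrations, Hecke modifications, and the BPS ring]
{Perverse filtrations, Hecke modifications, and the refined BPS ring of local $\BP^2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
By the $P=C$ theorem, the associated graded of the perverse filtration for the moduli of 1-dimensional stable sheaves on $\BP^2$ is a bigraded ring generated by tautological classes. We determine this ring in every degree, and for every ample class on a del Pezzo surface. It is the Gorenstein algebra of a functional given by an explicit quadratic recursion. In particular it depends neither on the Euler characteristic nor on the polarization. We show that the independence is sharp by computing the first tautological integrals that do depend on the Euler characteristic. The formulas for the integrals hold for virtual classes on every surface with $p_g=q=0$.
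\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents
\setcounter{section}{-1}

\section{Introduction}

All varieties are complex, and cohomology has rational coefficients.

\subsection{Refined BPS invariants and $P=C$}
Let $S$ be a nonsingular projective surface with $p_g=q=0$, canonical class $K$, and polarization $H$. The main example is $\BP^2$ with the class of a line. For a nonzero effective class $\beta$ we put
\[
d=H\cdot\beta,\quad r=-K\cdot\beta,\quad g=1+\frac{\beta^2-r}{2},\quad b=\frac{\beta^2+r}{2},\quad N=b+g .
\]
For $\chi$ coprime to $d$, let $M_{\beta,\chi}$ be the moduli space of $H$-stable 1-dimensional sheaves of class $\beta$ and Euler characteristic $\chi$. Its virtual dimension is $N$. On $\BP^2$ we write $M_{d,\chi}$. A family $F$ of sheaves has tautological classes
\[
c_k(\gamma)(F)=\int_S\gamma\cdot\ch_{k+1}(F),\qquad \gamma\in H^*(S).
\]
Following \cite{PS,PSSZ}, we replace a universal sheaf $\BF$ by the formal twist $\overline\BF=\BF e^{\delta}$, with $\delta\in\BQ H\oplus H^2(M_{\beta,\chi})$, on which $c_1(\one)$ and $c_1(H)$ vanish. The step $C_k$ of the Chern filtration is spanned by the products $\prod_i c_{k_i}(\gamma_i)(\overline\BF)$ with $\sum_i k_i\le k$.

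Suppose that $S$ is del Pezzo and $\beta$ is ample. Then $M_{\beta,\chi}$ is nonsingular, and the support map to $|\beta|=\BP^b$ defines a perverse filtration $P_0\subset\dots\subset P_{2g}$ on its cohomology. The refined BPS invariants of $\mathrm{Tot}(K)$ are
\[
n_\beta^{i,j}=\dim\Gr^P_iH^{i+j}(M_{\beta,\chi}).
\]
Kononov, Pi, and Shen \cite{KPS} conjectured that $P=C$ on $H^{\le 2d-4}(M_{d,\chi})$. They proved this for $d=3,4$, where they also computed the perverse filtration from a presentation of the cohomology ring. Kononov, Lim, Moreira, and Pi \cite{KLMP} extended the conjecture to the whole cohomology and the computation to $d=5$. After work of Maulik--Shen--Yin \cite{MSY} and Yuan \cite{Yuan}, the original conjecture was proved by Pi--Shen--Si--Zhang \cite{PSSZ}. Zhao has now proved the extended one.

\begin{thm}[{\cite[Theorem 1.2]{Zhao}}]\label{thm:zhao}
If $S$ is del Pezzo, $\beta$ is ample, and $\gcd(d,\chi)=1$, then $P_kH^*(M_{\beta,\chi})=C_kH^*(M_{\beta,\chi})$ for all $k$.
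\end{thm}

Thus $\Gr^PH^*(M_{\beta,\chi})$ is a bigraded ring, generated by tautological classes, with Hilbert function $n_\beta^{i,j}$. Theorem \ref{thm:zhao} leaves open what its relations are. In other words, it does not say which polynomials of Chern degree $k$ have perversity exactly $k$. We answer this question for all $\beta$ and $\chi$ as in that theorem.

\subsection{A quadratic recursion}\label{sec:rec}
Let $\BD_\beta$ be the commutative $\BQ$-algebra generated by symbols $c_k(\gamma)$, $k\ge0$, linear in $\gamma$, with relations $c_0(\one)=0$ and $c_0(D)=\beta\cdot D$ for $D\in H^2(S)$. For $\gamma\in H^{2j}(S)$, the symbol $c_k(\gamma)$ has \emph{degree} $k+j-1$ and \emph{Chern degree} $k$. Let $\partial$ be the derivation $c_k(\gamma)\mapsto c_{k-1}(\gamma)$, where $c_{-1}=0$. Elements of $\ker\partial$ are called \emph{invariant}. We set
\[
\kappa=c_1(\one),\qquad u=c_1(H)/d,\qquad \xi=c_0(\pt),\qquad \theta=\kappa u-c_2(\one).
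\]
The elements $\kappa,\xi,\theta$ are invariant. Since $\partial u=1$, we have $\BD_\beta=(\ker\partial)[u]$. Hence
\[
A_\beta:=\ker\partial/(\kappa)\;\simeq\;\BD_\beta/(\kappa,u)
\]
is the polynomial ring on the normalized tautological symbols. The first description shows that $A_\beta$ and $\theta\in A_\beta$ do not depend on $H$.

Fix a homogeneous basis $\gamma_i$ of $H^*(S)$ containing $\one$, with dual basis $\gamma^i$. Write $\bc_k=\sum_i\gamma^i\otimes c_k(\gamma_i)$ and $\partial_{k,i}=\partial/\partial c_k(\gamma_i)$. The first ingredient of the recursion is the operator
\begin{equation}\label{eq:f}
\begin{split}
\ff={}&\frac12\sum_{k,l\ge1}\sum_{i,j}\binom{k+l-2}{k-1}c_{k+l-2}(\gamma_i\gamma_j)\,\partial_{k,i}\partial_{l,j}\\
&-\frac12\sum_{k\ge2}\sum_i\Big(c_{k-2}(K\gamma_i)+\sum_{j+l=k-2}\frac{j!\,l!}{(k-1)!}\int_S\gamma_i\bc_j\bc_l\Big)\partial_{k,i}.
\end{split}
\end{equation}
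It lowers the degree by $1$ and the Chern degree by $2$, and it acts on $\ker\partial/(\kappa)=A_\beta$ by Lemma \ref{lem:sl2}.

The second ingredient is attached to a decomposition $\beta=\beta_1+\beta_2$ into nonzero effective classes. For $a\in\BD_\beta$, let $a(z)\in(\BD_{\beta_1}\otimes\BD_{\beta_2})[z]$ be its image under
\[
c_k(\gamma)\mapsto c_k(\gamma)\otimes1+1\otimes e^{z\partial}c_k(\gamma).
\]
With superscripts indicating the two factors, put
\[
E(z)=z^{-\beta_1\cdot\beta_2}\exp\Big(\sum_{j+k>0}(-1)^k\frac{(j+k-1)!}{z^{j+k}}\int_S\bc^{(1)}_j\bc^{(2)}_k\Big).
\]
Given functionals $\Phi_{\beta_i}$ on $A_{\beta_i}$, we define
\[
[p]_{\beta_1,\beta_2}=(-1)^{\beta_1\cdot\beta_2}\,(\Phi_{\beta_1}\otimes\Phi_{\beta_2})\Res\big(E(z)^2p(z)\big),
\]
where $\Res$ takes the coefficient of $z^{-1}$. We apply this to $p=a(z)$ and to its derivative $p=a'(z)$, with $a$ invariant. The residue is then invariant in both factors, and the result depends only on the class of $a$ in $A_\beta$. Sums over $\beta_1+\beta_2=\beta$ always run over ordered decompositions.

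Given rational numbers $\nu_\beta$, we now define $\Phi_\beta\colon A_\beta\to\BQ$ by induction on $d$. It vanishes outside the part of degree $N$ and Chern degree $2g$. On that part,
\begin{equation}\label{eq:rec}
\Phi_\beta(a)=\nu_\beta\,\frac{\ff^{\,g}a}{g!\,\xi^b}
-\frac14\sum_{j=1}^{g}\frac{(g-j)!}{j!\,g!}\sum_{\beta_1+\beta_2=\beta}\big[(\theta^j\ff^{\,j-1}a)'(z)\big]_{\beta_1,\beta_2}.
\end{equation}
Here $\ff^{\,g}a$ has Chern degree $0$, so it is a rational multiple of $\xi^b$ (and zero if $b<0$). \emph{On a del Pezzo surface we take $\nu_\beta=1$ if $|\beta|$ contains a nonsingular connected curve, and $\nu_\beta=0$ otherwise.} On $\BP^2$ every $\nu_\beta$ is $1$.

\subsection{Main results}
\begin{thm}\label{thm:ring}
Let $S$ be del Pezzo, $\beta$ ample, and $\gcd(d,\chi)=1$. The map $a\mapsto a(\overline\BF)$ induces an isomorphism of bigraded algebras
\[
A_\beta/I_\beta\xrightarrow{\ \sim\ }\Gr^PH^*(M_{\beta,\chi}),\qquad
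I_\beta=\{a\in A_\beta:\ \Phi_\beta(aA_\beta)=0\}.
\]
In particular this algebra, together with its tautological generators, is independent of $\chi$ and $H$.
\end{thm}

So a polynomial of Chern degree $k$ has perversity exactly $k$ if and only if it is not in $I_\beta$. Each $n_\beta^{i,j}$ is the rank of a finite matrix $\big(\Phi_\beta(a_1a_2)\big)$ indexed by monomials. The rings $H^*(M_{d,\chi})$ themselves do depend on $\chi$ \cite{LMP1}, and we find that they all degenerate to the same algebra. We describe $I_\beta$ as an annihilator, and do not determine a minimal set of generators for it.

Theorem \ref{thm:ring} follows from Theorem \ref{thm:zhao} and the next result, whose proof does not use Theorem \ref{thm:zhao}. For $x\in\BQ\setminus\BZ$ we write $(\!(x)\!)=x-\lfloor x\rfloor-\frac12$.

\begin{thm}\label{thm:int}
Let $(S,H)$ be any polarized surface with $p_g=q=0$. There are numbers $\nu_\beta$ such that the following holds for every nonzero effective $\beta$ and every $\chi$ coprime to $d$. If $a\in A_\beta$ has degree $N$ and Chern degree $k$, then
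\[
\int_{[M_{\beta,\chi}]^{\vir}}a(\overline\BF)=
\begin{cases}
0,&k<2g,\\[2pt]
\Phi_\beta(a),&k=2g,\\[2pt]
\displaystyle-\frac12\sum_{\beta_1+\beta_2=\beta}\saw{\frac{\chi\,H\cdot\beta_2}{d}}\,[a(z)]_{\beta_1,\beta_2},&k=2g+1 .
\end{cases}
\]
The integrals with $k>2g+1$ are also determined recursively by the numbers $\nu_{\beta'}$ with $H\cdot\beta'\le d$. For del Pezzo surfaces, these numbers are the ones specified above.
\end{thm}

The last case shows that the independence of $\chi$ stops exactly at Chern degree $2g$.

\begin{cor}\label{cor:sharp}
On $\BP^2$, for each $d\ge3$ there is a monomial of Chern degree $2g+1$ whose integral over $M_{d,\chi}$ determines $\chi$ modulo $d$.
\end{cor}

The proof compares $M_{\beta,\chi-1}$ and $M_{\beta,\chi}$ through sheaves with a quotient of length one. Such a Hecke modification does not preserve stability, and the failure is a sum of wall-crossing terms. We show that these terms are small for the Chern filtration, and we compute their leading parts.

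\subsection{Comparison with earlier work}
Maulik and Shen \cite{MS} proved that the numbers $n_\beta^{i,j}$ are independent of $\chi$ on toric del Pezzo surfaces. Theorem \ref{thm:ring} lifts this to rings. For ample classes on del Pezzo surfaces, the case $k<2g$ of Theorem \ref{thm:int} already follows from \cite{Zhao}. For vector bundles on a curve, Lim, Moreira, and Pi \cite{LMP2} found the top Chern degree and showed that the corresponding integrals do not depend on the degree of the bundles. Zhao \cite[Section 1]{Zhao} mentions talks on further work of theirs using parabolic sheaves. We have not seen a written account, and our vanishing and independence statements may overlap with it. To our knowledge the recursion \eqref{eq:rec} and the formula in Chern degree $2g+1$ are new. An analog of the independence is the intrinsic cohomology ring of universal compactified Jacobians, due to Bae--Maulik--Shen--Yin; see \cite{MSY2}.

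Several tools are borrowed. The operator $\ff$ is a surface version of Polishchuk's operator on the tautological ring of a Jacobian \cite{Pol}. Residue formulas for Hecke operators, and the idea of extracting an $\mathfrak{sl}_2$-triple from them, come from \cite{HMMS,MMSV}. Hecke operators were used for $\chi$-independence on symplectic surfaces in \cite{DHKSV}, and they were combined with wall-crossing for parabolic bundles in \cite{ST}. The use of full flags to make walls simple is due to Mochizuki \cite{Moc}. The bracket $[a(z)]_{\beta_1,\beta_2}$ is the leading term of Joyce's Lie bracket \cite{Joyce}.

\section{Tautological classes, Hecke operators, and an $\mathfrak{sl}_2$-triple}

This section contains the algebraic part of the argument.

\subsection{The defect}
The \emph{defect} of a homogeneous element is its degree minus its Chern degree. Thus $c_k(\gamma)$ has defect $j-1$ for $\gamma\in H^{2j}(S)$. On $H^*(S)\otimes\BD_\beta(\!(z^{-1})\!)$ we give $H^{2j}(S)$ degree and defect $j$, and we give $z$ degree $1$ and defect $0$. Then $\partial$ preserves the defect, $\int_S$ lowers it by $2$, and the operators
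\[
U(z)=\sum_{k\ge0}\frac{k!\,\bc_k}{z^{k+1}},\qquad
V(z)=\sum_{k\ge1}\sum_i\frac{z^{k-1}}{(k-1)!}\,\gamma_i\,\partial_{k,i}
\]
raise it by $1$. In this notation
\begin{equation}\label{eq:fres}
\ff=\frac12\Res\int_S\big(UV^2-U^2V-KUV'\big).
\end{equation}
The functional $\Phi_\beta$ lives in defect $N-2g=r-1$. Since $r$ is additive in $\beta$, the functional $\Phi_{\beta_1}\otimes\Phi_{\beta_2}$ lives in defect $r-2$. This difference of one drives all our estimates.

Let $\varphi\in H^*(S)\otimes\BD_\beta$. Given a family $F$ of class $\beta$ and a family of points $x\in S$ over the same base, we obtain a cohomology class $\varphi(F)$ by pulling back $H^*(S)$ along $x$. By Grothendieck--Riemann--Roch, $\ch(\CO_x)$ is the push-forward of $\mathrm{td}(S)^{-1}=1+K/2+\cdots$ along the graph of $x$. Therefore
\begin{equation}\label{eq:rules}
\begin{gathered}
\varphi(Fe^z)=(e^{z\partial}\varphi)(F),\qquad e(F_x^\vee e^z)=e^{-U(z)},\\
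\varphi(F+\CO_xe^z)=\big(\exp(V+\tfrac12KV'+\cdots)\varphi\big)(F).
\end{gathered}
\end{equation}
Here $F_x$ is the derived fiber, $e(-)$ is the Euler class expanded in $z^{-1}$, and the omitted terms raise the defect by at least $3$. We use the left-hand sides also as names for the universal expressions on the right.

In the same way we form
\[
G(z)=e\big(\RHom(F_1,F_2e^z)+\RHom(F_2e^z,F_1)\big)\in(\BD_{\beta_1}\otimes\BD_{\beta_2})(\!(z^{-1})\!).
\]
In $\int_S\ch(F_1)^\vee\ch(F_2)\mathrm{td}(S)$, the terms containing $\mathrm{td}_l(S)$ have defect $l$. By Newton's identities, $E(z)$ is the defect $0$ part of $e(\RHom(F_1,F_2e^z))$. Serre duality then gives
\begin{equation}\label{eq:G}
G=G_0+(\text{terms of positive defect}),\qquad G_0=(-1)^{\beta_1\cdot\beta_2}E^2 .
\end{equation}
Let $\partial^{(1)},\partial^{(2)}$ denote $\partial$ on the two factors. On $G$, on $E$, and on $a(z)$ with $a$ invariant, we have
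\begin{equation}\label{eq:transl}
\partial^{(2)}=-\partial^{(1)}=d/dz .
\end{equation}
So the residue of a product of such series and their derivatives is invariant in both factors. Exchanging the factors and replacing $z$ by $-z$ shows that
\begin{equation}\label{eq:sym}
[a(z)]_{\beta_2,\beta_1}=-[a(z)]_{\beta_1,\beta_2},\qquad [a'(z)]_{\beta_2,\beta_1}=[a'(z)]_{\beta_1,\beta_2}.
\end{equation}

On $M_{\beta,\chi}$ we have $\kappa(\BF)=\chi-r/2$. Let $\mathsf t$ be the derivation $c_k(\gamma)\mapsto c_{k-1}(\gamma H)$. It commutes with $\partial$ and raises the defect by $1$. For invariant $a$, the effect of normalization is
\begin{equation}\label{eq:norm}
a(\overline\BF)=\Big(\exp\Big(\frac{r/2-\chi}{d}\,\mathsf t\Big)a\Big)(\BF).
\end{equation}

\subsection{Hecke operators}
Define three maps $H^*(S)\otimes\BD_\beta\to\BD_\beta$ by
\begin{gather*}
T^+\varphi=\Res\int_Se^{U(z)}\varphi(Fe^{-z}),\qquad
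T^-\varphi=-\Res\int_Se^{-U(z+K)}\varphi(Fe^{-z}+\CO_x),\\
\sT(\gamma\otimes a)=\sum_{k\ge0}(-1)^kc_k(\gamma)\,\partial^ka .
\end{gather*}
The map $\sT$ lowers the defect by $1$. We abbreviate $\one\otimes a$ and $H\otimes a$ to $a$ and $Ha$.

\begin{lem}\label{lem:hecke}
The elements $T^\pm\varphi$ are invariant. For homogeneous $\varphi$, both are equal to $\sT\varphi$ plus terms of higher defect. If $a$ is invariant, of Chern degree $k$ and defect $s$, then
\begin{align*}
T^+(a)&=0,& T^-(a)&=\ff a+(\textup{defect}>s+1),\\
T^+(Ha)&=d\,a,& T^-(Ha)&=d\,a+(\textup{defect}>s),\\
T^+(ua)&=-\big(\kappa+\tfrac12\beta^2\big)a,&
T^-(ua)&=\big(-\kappa+\tfrac12\beta^2-r+1-k\big)a+(\textup{defect}>s).
\end{align*}
\end{lem}

\begin{proof}
Replacing $F$ by $Fe^y$ in either integrand amounts to replacing $z$ by $z-y$, which does not change the residue. This proves invariance. The factors involving $\varphi$ are polynomial in $z$. We may therefore replace the two kernels by
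\[
e^U-1=U+\tfrac12U^2+\cdots,\qquad 1-e^{-U(z+K)}=U+\big(KU'-\tfrac12U^2\big)+\cdots .
\]
The omitted terms have defect at least $3$, and every term other than $U$ is $O(z^{-2})$. The common leading term of $T^\pm\varphi$ is $\Res\int_SUe^{-z\partial}\varphi=\sT\varphi$.

Let $\sC$ be the operator of multiplication by the Chern degree. The values of $\Res\int_S$ that we need are
\[
\begin{array}{c|c|c|c|c|c|c}
U&HU&zU&zU^2&zKU'&UV&zUV\\ \hline
0&d&\kappa&\beta^2&r&\partial&\sC
\end{array}
\]
Since $a(Fe^{-z})=a$ and $u(Fe^{-z})=u-z$, they give the formulas for $T^+$ and for $T^-(Ha)$. By invariance,
\[
a(Fe^{-z}+\CO_x)=a(F+\CO_xe^z)=\big(1+V+\tfrac12KV'+\tfrac12V^2+\cdots\big)a .
\]
The part of $T^-(a)$ of defect $s-1$ is zero, and the part of defect $s$ is $\partial a=0$. The part of defect $s+1$ is
\[
\Res\int_S\Big(\big(KU'-\tfrac12U^2\big)V+\tfrac12KUV'+\tfrac12UV^2\Big)a .
\]
Integration by parts and \eqref{eq:fres} identify this with $\ff a$. Finally $u(Fe^{-z}+\CO_x)=u-z+H/d$. So the part of $T^-(ua)$ of defect at most $s$ is
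\[
\Res\int_S\Big((u-z)\big(U+KU'-\tfrac12U^2+UV\big)+\tfrac1dHU\Big)a
=\big(-\kappa-r+\tfrac12\beta^2-k+1\big)a.\qedhere
\]
\end{proof}

\subsection{The $\mathfrak{sl}_2$-triple}
\begin{lem}\label{lem:sl2}
The operator $\ff$ acts on $A_\beta$, where $[\theta,\ff]=\sC-g$. If $a\in A_\beta$ has Chern degree $g+s$ with $s\ge0$, then
\begin{equation}\label{eq:sl2}
a=\frac{\theta^s\ff^{\,s}a}{(s!)^2}-\sum_{j=1}^s\frac{(s-j)!}{j!\,s!}\,\ff\big(\theta^j\ff^{\,j-1}a\big).
\end{equation}
In particular, every homogeneous element of Chern degree greater than $2g$ lies in $\ff A_\beta$.
\end{lem}

\begin{proof}
For homogeneous invariant $a$, the element $\ff a$ is a homogeneous component of $T^-(a)$, hence invariant. From \eqref{eq:f} we read off
\[
[\ff,\kappa]=\partial,\qquad [\ff,c_2(\one)]=\sC+\tfrac12(r-\beta^2)=\sC+1-g .
\]
The first identity shows that $\ff$ descends to $A_\beta$. Together they give
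\[
\ff(\theta a)=\theta\,\ff a+(g-\sC)a+\kappa\big(\ff(ua)-u\,\ff a\big),
\]
which is the commutation relation. Iterating it, we get for $a$ of Chern degree $g+s$
\[
(j+1)(s-j)\,\theta^j\ff^{\,j}a=\theta^{j+1}\ff^{\,j+1}a-\ff(\theta^{j+1}\ff^{\,j}a).
\]
Multiply by $(s-j-1)!/((j+1)!\,s!)$ and sum over $0\le j<s$ to obtain \eqref{eq:sl2}. If $s>g$, then $\ff^{\,s}a$ has negative Chern degree and vanishes.
\end{proof}

\section{Pairs, flags, and wall-crossing}

\subsection{Overview}
We construct a sequence of moduli spaces which starts and ends with the empty set. The vanishing of the total wall-crossing is the identity \eqref{eq:master}, from which Theorem \ref{thm:int} will follow. In this section $\chi$ is any integer. For a sheaf $B$ of dimension at most $1$ we write $d(B)=H\cdot c_1(B)$. The numbers attached to a class $\beta_i$ are denoted by $d_i,r_i,g_i$.

\subsection{Pairs}
A \emph{pair} of class $(\beta,\chi)$ consists of a point $x\in S$, a sheaf $F$ of dimension at most $1$ and of class $(\beta,\chi)$, and a map $q\colon F\to\CO_x$. Isomorphisms of pairs are the identity on $\CO_x$. For $\tau\in\BQ$, the pair is \emph{$\tau$-semistable} if
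\begin{equation}\label{eq:ss}
\chi(B)\le\tau d(B)\ \text{ for all } B\subset\ker q,\qquad
\chi(B)\ge\tau d(B)\ \text{ for all } F\twoheadrightarrow B .
\end{equation}
For $\beta=0$, the semistable pairs over $x$ are $0\to\CO_x$ and the identity of $\CO_x$. For $\beta\neq0$, let $\FX_\tau$ be the stack of $\tau$-semistable pairs. Taking $B=\ker q$ and $B=F$ shows that it is empty unless $\chi-1\le\tau d\le\chi$. Moreover $q=0$ forces $\tau d=\chi$. If $F$ is not pure, then $F=\ker q\oplus\CO_x$, which forces $\tau d=\chi-1$.

\begin{lem}\label{lem:gms}
The stack $\FX_\tau$ is of finite type and has a projective good moduli space.
\end{lem}

\begin{proof}
We reduce to the same statement for semistable sheaves \cite{Sim}. If $\tau d=\chi$, then $F$ is any semistable sheaf and $q\in\Hom(F,\CO_x)$ is arbitrary. If $\tau d=\chi-1$, then $\ker q$ is any semistable sheaf, and the pair is given by an arbitrary class in $\Ext^1(\CO_x,\ker q)$. In both cases $\FX_\tau$ is an affine cone over the product of $S$ and a stack of semistable sheaves. The scalar automorphisms contract the cone, so it has the same good moduli space as its base.

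Let $\chi-1<\tau d<\chi$. As $\tau\ne0$, we can choose $k\in\BZ$ and $y\in\BQ_{>0}$ with $\chi+k=\tau(d+y)$. Identify $S$ with $S\times0\subset S\times\BP^1$, polarize $S\times\BP^1$ by $H+y[S]$, and put $\ell=x\times\BP^1$. To a pair with $F$ pure and $q\ne0$ we attach the sheaf
\[
\widetilde F=\ker\big(F\oplus\CO_\ell(k)\to\CO_x\big),
\]
which has slope $\tau$. A subsheaf of $\widetilde F$ which is generically zero along $\ell$ is a subsheaf of $\ker q$. A pure 1-dimensional quotient which is generically zero along $\ell$ is a quotient of $F$. So $\widetilde F$ is semistable if and only if \eqref{eq:ss} holds.

Consider the closed substack of those $(x,\widetilde F)$ for which $\widetilde F$ is semistable, has these numerical invariants, and is an $\CO_{S\cup\ell}$-module. Such a sheaf embeds in $F\oplus L$, where $F$ and $L$ are its maximal pure quotients on $S$ and on $\ell$. The cokernel is a quotient both of $F$ and of the line bundle $L$, so its length is at most $1$. It is nonzero because $\tau d\notin\BZ$. Semistability gives $\chi(F)-1\le\tau d\le\chi(F)$, so $\chi(F)=\chi$. Thus $\widetilde F$ comes from a point of $\FX_\tau$.

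Over a reduced base we can invert this construction. The restriction $F=\widetilde F|_S$ is flat because its Hilbert polynomial is constant. The kernel of $\widetilde F\to F$ is $\CO_\ell(k-1)$, up to a line bundle from the base. The extension class in $\Ext^1(F,\CO_\ell(k-1))=\Hom(F,\CO_x)$ recovers $q$. Hence the map from $\FX_\tau\times B\Gm$ to this closed substack is an isomorphism on reductions. It is therefore finite, and the lemma follows.
\end{proof}

\subsection{Flags}
Each statement below involves finitely many bounded families of sheaves. We fix an integer $m$ so large that all their members are $m$-regular. A \emph{flag} on $F$ is a full flag $\Lambda_\bullet$ in $H^0(F(mH))$, which has dimension $n=\chi+md$. A subquotient $B$ in these families inherits a flag, whose jumps form a set $I(B)\subset\{1,\dots,n\}$.

Choose rational weights $w_1>\dots>w_n$ and write $w(I)=\sum_{i\in I}w_i$. We always assume that $w$ is \emph{generic}:
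\[
w(I)/e\ne w(J)/e'\quad\text{for disjoint nonempty $I,J$ and integers }1\le e,e'\le d .
\]
Subcollections $w_I$ of generic weights are generic. We write $w\setminus i$ for $w$ with $w_i$ removed.

Let $t=\tau+\sigma\epsilon\in\BQ+\BQ\epsilon$, where $\epsilon$ is a positive infinitesimal. A flagged pair is \emph{$t$-semistable} if it satisfies \eqref{eq:ss} and, whenever equality holds there,
\begin{equation}\label{eq:flagss}
w(I(B))\le\sigma d(B)\ \text{ for } B\subset\ker q,\qquad w(I(B))\ge\sigma d(B)\ \text{ for } F\twoheadrightarrow B.
\end{equation}
It is \emph{stable} if \eqref{eq:flagss} is strict for $B\ne0$. A flagged sheaf is \emph{stable} if the sheaf is semistable and $w(I(B))/d(B)<w(I(F))/d$ for all proper nonzero subsheaves of the same slope. For flagged sheaves, equality cannot occur because $w$ is generic.

These are GIT conditions. Write $\FX_\tau=[Q/\mathrm{GL}_n]$, where $Q$ parameterizes pairs with a basis of $H^0(F(mH))$. Then $Q$ is affine over the good moduli space. On $Q\times\Fl_n$ take the relatively ample linearization
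\[
L_\sigma=\big(\det R\Gamma(F(H))\otimes\det R\Gamma(F)^{-1}\big)^{\sigma}\otimes\bigotimes_i(\Lambda_i/\Lambda_{i-1})^{-w_i}.
\]
The relative Hilbert--Mumford criterion \cite{GHH} tests the one-parameter subgroups which have a limit in $Q$. These are the filtrations built from subsheaves and quotients $B$ giving equality in \eqref{eq:ss}. Scaling such a $B$ acts on $L_\sigma$ with weight $\sigma d(B)-w(I(B))$. So the criterion is \eqref{eq:flagss}, and by Lemma \ref{lem:gms} the quotient is projective. The same argument, with $\sigma=w(I(F))/d$, gives a projective moduli space $Y_{\chi,w}$ of stable flagged sheaves.

A \emph{type} is a triple $\omega=(\beta_2,\chi_2,I)$ such that $\beta_2$ is nonzero and effective, $\beta_1=\beta-\beta_2$ is effective or zero,
\[
\frac{\chi-1}{d}\le\frac{\chi_2}{d_2}\le\frac\chi d,\qquad\text{and}\qquad |I|=n_2:=\chi_2+md_2 .
\]
Its \emph{wall} is $t_\omega=(\chi_2+w(I)\epsilon)/d_2$. There are finitely many types. If $t$ is not a wall, then semistable flagged pairs are stable, and they form a projective scheme $X_t$. It changes only when $t$ crosses a wall.

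Let $F'=[F\to\CO_x]$, placed in degrees $0$ and $1$. The derived stack of pairs has tangent complex $\RHom(F,F')[1]$ relative to $S$. For a semistable pair we have $\Ext^3(F,F')=0$: either $F'$ is a sheaf, or $q=0$ and $F$ is pure. So this stack and its flag bundle are quasi-smooth. The same holds for sheaves. Hence $X_t$ and $Y_{\chi,w}$ have virtual classes \cite{STV}. With $T_\Fl$ the tangent bundle along the flags, set
\[
\Psi_t(\varphi)=\frac1{n!}\int_{[X_t]^\vir}\varphi(F)\,e(T_\Fl),\qquad
\langle a\rangle_{\chi,w}=\frac1{n!}\int_{[Y_{\chi,w}]^\vir}a(F)\,e(T_\Fl)
\]
for $\varphi\in H^*(S)\otimes\BD_\beta$ and invariant $a$. For the two pairs with $\beta=0$, the functional $\Psi$ is integration over $S$. If $\gcd(d,\chi)=1$, then $Y_{\chi,w}$ is a flag bundle over $M_{\beta,\chi}$, and
\begin{equation}\label{eq:coprime}
\langle a\rangle_{\chi,w}=\int_{[M_{\beta,\chi}]^\vir}a(\BF).
\end{equation}

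\subsection{Wall-crossing}
Fix a type $\omega$, and let $J$ be the complement of $I$. By genericity, $t_\omega$ is not a wall for pairs of class $(\beta_1,\chi-\chi_2)$ with weights $w_J$. Let $X^{(1)}$ and $\Psi^{(1)}$ be their moduli space and functional at $t_\omega$. Let $Y^{(2)}$ and $\langle-\rangle^{(2)}$ be those of flagged sheaves of class $(\beta_2,\chi_2)$ with weights $w_I$.

\begin{prop}\label{prop:wc}
When $t$ increases across a wall $t_0$, the number $\Psi_t(\varphi)$ increases by $\sum_{t_\omega=t_0}W_\omega(\varphi)$, where
\[
W_\omega(\varphi)=\binom n{n_2}^{-1}\big(\Psi^{(1)}\otimes\langle-\rangle^{(2)}\big)
\Res\Big(\varphi(F_1+F_2e^z)\,e\big(\RHom(F_1,F_2e^z)+\RHom(F_2e^z,F_1')\big)\Big).
\]
\end{prop}

\begin{proof}
This is the master space argument of \cite{Tha,Moc}. Write $t_0=\tau+\sigma\epsilon$. A strictly $t_0$-semistable flagged pair degenerates to the direct sum of a flagged pair $F_1$ and a flagged sheaf $F_2$, of some type with $t_\omega=t_0$. Both summands are stable. Otherwise a further degeneration would produce two disjoint nonempty sets with $w(I)/e=\sigma=w(I')/e'$. Conversely, every such sum is $t_0$-semistable. So the closed orbits that are not stable are parameterized by the spaces $X^{(1)}\times Y^{(2)}$, and their stabilizer is the group $\Gm$ scaling $F_2$.

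Let $L_\pm$ be a common power of $L_{\sigma\pm\eta}$, with $\eta>0$ small. The stabilizer acts on $L_+\otimes L_-^{-1}$ with a nonzero weight $k$, proportional to $d_2$. Therefore the GIT quotient stack of $\BP(L_-\oplus L_+)$ over $Q\times\Fl_n$ is a proper Deligne--Mumford stack. Scaling $L_+$ gives it a $\Gm$-action. The fixed locus consists of the two spaces $X_t$ adjacent to the wall, and of a $\mu_k$-gerbe over each $X^{(1)}\times Y^{(2)}$. The quotient is smooth over the stack of flagged pairs, so it has an equivariant perfect obstruction theory.

Apply virtual localization \cite{GP} to $\varphi(F)e(T_\Fl)/n!$, and take the residue in the equivariant parameter. The total is zero. The two spaces $X_t$ contribute the difference of the two values of $\Psi_t(\varphi)$. Over $X^{(1)}\times Y^{(2)}$ we have $F=F_1+F_2e^z$ and $F'=F_1'+F_2e^z$. The fixed part of the tangent complex is that of $X^{(1)}\times Y^{(2)}$. The moving part is
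\[
-\RHom(F_1,F_2e^z)-\RHom(F_2e^z,F_1')+T_\Fl^{\mathrm{mov}} .
\]
The last summand cancels against the moving part of $e(T_\Fl)$. What remains of $e(T_\Fl)$ is the product of the Euler classes for the two smaller flag varieties. The factor $1/k$ from the gerbe cancels when the residue is rewritten in the variable $z$, and the factorials give the binomial coefficient.

The resulting sign is the same for all types, and we can read it off when the only normal direction is a vector space $\Ext^1(F_1,F_2)$. Nonsplit extensions with $F_2$ as a subobject are stable for $t>t_0$. They form a projective space with hyperplane class $z$, on which the integral of a polynomial $p(z)$ is $\Res\big(p(z)/e(\Ext^1(F_1,F_2)e^z)\big)$. This is the stated sign.
\end{proof}

There are two kinds of types with $\beta_1=0$. If $F_1=0$, the wall is
\[
t^+=\big(\chi+(w_1+\dots+w_n)\epsilon\big)/d .
\]
Here $F_1'=\CO_x[-1]$, and by \eqref{eq:rules} the Euler class in $W_\omega$ is $e^{U(-z)}$. Replacing $z$ by $-z$ gives $W_\omega(\varphi)=-\langle T^+\varphi\rangle_{\chi,w}$. If $F_1=\CO_x$, then $J=\{i\}$ for some $i$, and the wall is
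\[
t_i^-=t^+-(1+w_i\epsilon)/d .
\]
Here $F_1'=0$ and $\RHom(\CO_x,F_2)=(F_2\otimes K^{-1})_x[-2]$, so the Euler class is $e^{-U(K-z)}$. This gives $W_\omega(\varphi)=\frac1n\langle T^-\varphi\rangle_{\chi-1,w\setminus i}$.

We call the types with $\beta_1\ne0$ \emph{inner}. Since $X_t$ is empty for $t\ll0$,
\begin{equation}\label{eq:psi}
\Psi_t(\varphi)=\frac1n\sum_{t_i^-<t}\langle T^-\varphi\rangle_{\chi-1,w\setminus i}
-1_{t^+<t}\,\langle T^+\varphi\rangle_{\chi,w}+\sum_{\omega\text{ inner},\ t_\omega<t}W_\omega(\varphi).
\end{equation}
For a function $Z$ of $(\chi,w)$, write $\Av Z_{\chi,w}=\frac1n\sum_iZ_{\chi-1,w\setminus i}$. Since $X_t$ is also empty for $t\gg0$, we obtain
\begin{equation}\label{eq:master}
\langle T^+\varphi\rangle_{\chi,w}=\Av\langle T^-\varphi\rangle_{\chi,w}+\sum_{\omega\text{ inner}}W_\omega(\varphi).
\end{equation}

\section{Leading integrals and the recursion}

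\subsection{Overview}
We prove Theorem \ref{thm:int}, except for the values of $\nu_\beta$ on del Pezzo surfaces. In this section $\Phi_\beta$ denotes the functional of the next proposition, and brackets are formed with these functionals. We show in Section \ref{sec:end} that they satisfy \eqref{eq:rec}. Put
\[
\varepsilon(t)=\tfrac1n\#\{i:t_i^-<t\}-1_{t^+<t}.
\]

\begin{prop}\label{prop:main}
For each $\beta$ there is a functional $\Phi_\beta$ on $A_\beta$, supported in degree $N$ and defect $r-1$, with the following properties for all $\chi$, all $m\gg0$, all generic $w$, and all $t$ off the walls.
\begin{enumerate}
\item[(i)] If $a$ is invariant of defect $\ge r-1$, then $\langle a\rangle_{\chi,w}=\Phi_\beta(a)$.
\item[(ii)] If $\varphi$ has defect $\ge r$, then $\Psi_t(\varphi)=\varepsilon(t)\,\Phi_\beta(\sT\varphi)$.
\item[(iii)] If $a$ is invariant of defect $\ge r-1$, then $\Psi_t(a)=0$.
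\end{enumerate}
\end{prop}

We argue by induction on $d$, so we assume the proposition for all classes of smaller degree.

\subsection{The inner walls}
For an inner type, put $\varepsilon_\omega=\binom n{n_2}^{-1}\varepsilon^{(1)}(t_\omega)$, where $\varepsilon^{(1)}$ is the function $\varepsilon$ for the class $(\beta_1,\chi-\chi_2)$ and the weights $w_J$.

\begin{lem}\label{lem:inner}
Let $\omega$ be inner. If $\varphi$ has defect $\ge r$, then $W_\omega(\varphi)=0$. If $a$ is invariant of defect $\ge r-2$, then
\[
W_\omega(Ha)=\varepsilon_\omega\,d_1\,[a(z)]_{\beta_1,\beta_2},\qquad
W_\omega(a)=-\tfrac12\,\varepsilon_\omega\,[a'(z)]_{\beta_1,\beta_2}.
\]
Both expressions vanish if the defect of $a$ is greater than $r-2$.
\end{lem}

\begin{proof}
In $K$-theory $F_1'=F_1-\CO_x$. So the Euler class in $W_\omega$ is $G(z)\exp U^{(2)}(-z)$, and all its terms have nonnegative defect. By (i) and (ii), the functional $\Psi^{(1)}\otimes\langle-\rangle^{(2)}$ vanishes in defect $\ge r$. In defect $r-1$ it equals
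\[
\varepsilon^{(1)}(t_\omega)\,(\Phi_{\beta_1}\circ\sT)\otimes\Phi_{\beta_2}.
\]
This proves the first claim. For $\varphi=Ha$, only $H\cdot\Res(a(z)G_0)$ contributes. This residue is invariant in the first factor, so $\sT$ replaces $H$ by $d_1$.

For $\varphi=a$, we expand the exponential. Its constant term gives $\Res(a(z)G)$, which is invariant in both factors and has defect $\ge r-2$. Each of its components has defect $\ge r_1-1$ in the first factor or $\ge r_2$ in the second. So it contributes zero, by (iii) or (i). The remaining terms have defect $\ge r-1$, and only $\Res\big(a(z)G_0U^{(2)}(-z)\big)$ can contribute. We apply $\sT$ to it, use \eqref{eq:transl}, and integrate by parts. The result is
\[
\Res\Big(a(z)G_0\sum_{j\ge0}\int_S\bc_j^{(1)}\Big(-\frac d{dz}\Big)^jU^{(2)}(-z)\Big).
\]
The inner sum is
\[
\sum_{j,k\ge0}(-1)^{k+1}\frac{(j+k)!}{z^{j+k+1}}\int_S\bc_j^{(1)}\bc_k^{(2)}=\frac{E'(z)}{E(z)} .
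\]
Since $G_0E'/E=\frac12G_0'$, we get $-\frac12\Res(a'(z)G_0)$, as required. The last assertion holds because $\Phi_{\beta_1}\otimes\Phi_{\beta_2}$ lives in defect $r-2$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:main}}
We use the following observation twice.
\begin{itemize}
\item[$(*)$] Suppose that $Z=\Av Z$, and that $Z_{\chi,w}$ is independent of $m$ and $w$ whenever $\gcd(d,\chi)=1$. Then $Z$ is constant.
\end{itemize}
Indeed, the value at a coprime $\chi_0$ propagates to all $\chi\ge\chi_0$, and $\chi_0$ can be arbitrarily negative.

Let $s\ge r-1$, and suppose that all the functionals $\langle-\rangle_{\chi,w}$ vanish in defect $>s$. This is true for $s\ge N$, because they live in degree $N$. Let $a$ be invariant of degree $N$ and defect $s$. The element $Ha$ has defect $\ge r$. So \eqref{eq:master} and Lemmas \ref{lem:hecke} and \ref{lem:inner} give
\begin{equation}\label{eq:av}
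\langle a\rangle_{\chi,w}=\Av\langle a\rangle_{\chi,w}.
\end{equation}

If $s\ge r$, the inner terms vanish for $\varphi=ua$ as well. Let $k=N-s$ be the Chern degree of $a$. The value of $\kappa$ is $\chi-r/2$ on the left of \eqref{eq:master}, and $\chi-1-r/2$ on the right. Using \eqref{eq:av}, we find
\[
-\big(\chi-\tfrac r2+\tfrac12\beta^2\big)\langle a\rangle_{\chi,w}
=\big(-\chi+1+\tfrac r2+\tfrac12\beta^2-r+1-k\big)\langle a\rangle_{\chi,w}.
\]
That is, $(k-2g)\langle a\rangle_{\chi,w}=0$. As $k\le N-r=2g-1$, the functionals vanish in defect $s$ too. By descending induction they vanish in every defect $\ge r$.

Now take $s=r-1$. By \eqref{eq:coprime}, \eqref{eq:av}, and $(*)$, the restriction of $\langle-\rangle_{\chi,w}$ to defect $r-1$ is independent of all choices. It kills $\kappa a_1$ for invariant $a_1$ of defect $r$, because $\kappa$ evaluates to a number. So it defines a functional $\Phi_\beta$ on $A_\beta$, and (i) holds.

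Parts (ii) and (iii) follow from \eqref{eq:psi}. In both cases the inner terms vanish by Lemma \ref{lem:inner}. For (ii), we have $\langle T^\pm\varphi\rangle=\Phi_\beta(\sT\varphi)$ by (i). For (iii), we have $T^+(a)=0$, and $T^-(a)$ has defect $\ge r$. \qed

\subsection{Counting walls}
Fix $\beta=\beta_1+\beta_2$. For $k\in\BZ$, let $p_{\chi,w}(\beta_2,k)$ be $1$ if $k/d_2>\chi/d$ and $0$ if $k/d_2<\chi/d$. In case of equality, let it be the proportion of subsets $I$ of size $k+md_2$ with $w(I)/d_2>w(J)/d_1$, where $J$ is the complement. Put
\[
\lambda_{\chi,w}(\beta_2)=\sum_{k\in\BZ}\big(1_{k>0}-p_{\chi,w}(\beta_2,k)\big).
\]
This is a finite sum. It equals $\lfloor d_2\chi/d\rfloor$ when $\gcd(d,\chi)=1$.

\begin{lem}\label{lem:count}
Let $\mu(\beta_2)$ be the sum of $\varepsilon_\omega$ over the inner types with given $\beta_2$. Then
\[
\mu(\beta_2)=\lambda_{\chi,w}(\beta_2)-\Av\lambda_{\chi,w}(\beta_2),\qquad \mu(\beta_1)+\mu(\beta_2)=1 .
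\]
\end{lem}

\begin{proof}
Fix $\chi_2$ and sum $\varepsilon_\omega$ over $I$. The second term of $\varepsilon^{(1)}$ contributes $-p_{\chi,w}(\beta_2,\chi_2)$. Since $(n-n_2)\binom n{n_2}=n\binom{n-1}{n_2}$, the first contributes $\Av p_{\chi,w}(\beta_2,\chi_2)$. These two expressions cancel for every $\chi_2$ outside the range allowed for types. Summing over $\chi_2$ proves the first formula.

Passing to complements gives $p_{\chi,w}(\beta_2,k)+p_{\chi,w}(\beta_1,\chi-k)=1$. Hence
\[
\lambda_{\chi,w}(\beta_1)+\lambda_{\chi,w}(\beta_2)=\sum_k(1_{k>0}-1_{k\ge\chi})=\chi-1,
\]
and the second formula follows.
\end{proof}

\subsection{Proof of Theorem \ref{thm:int}}\label{sec:end}
We lift elements of $A_\beta$ to homogeneous invariant elements of $\BD_\beta$.

\smallskip\noindent\emph{Chern degree at most $2g$.} By \eqref{eq:norm}, \eqref{eq:coprime}, and Proposition \ref{prop:main}(i), the integral is $0$ for $k<2g$ and $\Phi_\beta(a)$ for $k=2g$. To prove the recursion, apply \eqref{eq:master} to an invariant element $a$ of defect $r-2$. Lemmas \ref{lem:hecke} and \ref{lem:inner} give
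\[
0=\Phi_\beta(\ff a)-\frac12\sum_{\beta_1+\beta_2=\beta}\mu(\beta_2)\,[a'(z)]_{\beta_1,\beta_2}.
\]
By \eqref{eq:sym} and Lemma \ref{lem:count}, we may replace $\mu(\beta_2)$ by $\frac12$. Therefore
\begin{equation}\label{eq:key}
\Phi_\beta(\ff a)=\frac14\sum_{\beta_1+\beta_2=\beta}[a'(z)]_{\beta_1,\beta_2}.
\end{equation}
Put $\nu_\beta=\Phi_\beta(\theta^g\xi^b)/g!$ if $g,b\ge0$, and $\nu_\beta=0$ otherwise. If $g<0$, then $\Phi_\beta=0$. If $g\ge0$, we apply $\Phi_\beta$ to \eqref{eq:sl2} with $s=g$ and substitute \eqref{eq:key}. This gives \eqref{eq:rec}.

\smallskip\noindent\emph{Chern degree $2g+1$.} Now $a$ has degree $N$ and defect $r-2$. Let $a_1$ be the part of $T^-(Ha)$ of defect $r-1$. The identity \eqref{eq:master} for $Ha$ reads
\[
d\,\langle a\rangle_{\chi,w}=d\,\Av\langle a\rangle_{\chi,w}+\Phi_\beta(a_1)+\sum_{\beta_1+\beta_2=\beta}d_1\,\mu(\beta_2)\,[a(z)]_{\beta_1,\beta_2}.
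\]
By Lemma \ref{lem:count} and $(*)$, the function
\[
d\,\langle a\rangle_{\chi,w}-\chi\,\Phi_\beta(a_1)-\sum_{\beta_1+\beta_2=\beta}d_1\,\lambda_{\chi,w}(\beta_2)\,[a(z)]_{\beta_1,\beta_2}
\]
is constant. By \eqref{eq:norm}, replacing $a(\BF)$ by $a(\overline\BF)$ changes the integral by $(r/2-\chi)\Phi_\beta(\mathsf ta)/d$. So for coprime $\chi$,
\[
\int_{[M_{\beta,\chi}]^\vir}a(\overline\BF)+\sum_{\beta_1+\beta_2=\beta}\frac{d_1}d\saw{\frac{d_2\chi}d}[a(z)]_{\beta_1,\beta_2}
\]
is an affine function of $\chi$. It has period $d$, since $F\mapsto F(H)$ preserves the normalized classes. It is also odd. Indeed, the duality $F\mapsto\mathcal{E}xt^1(F,\CO_S(K))$ identifies $M_{\beta,\chi}$ with $M_{\beta,-\chi}$, respects virtual classes, and multiplies the normalized class $c_j(\gamma)$ by $(-1)^j$. So the function is zero. By \eqref{eq:sym}, the product $(\!(d_2\chi/d)\!)\,[a(z)]_{\beta_1,\beta_2}$ is symmetric in $\beta_1$ and $\beta_2$. We may thus replace $d_1/d$ by $\frac12$, which gives the stated formula.

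\smallskip\noindent\emph{Higher Chern degrees.} We determine all the functionals $\langle-\rangle_{\chi,w}$ and $\Psi_t$ by induction on $d$. The inner terms are then known. First let $\chi$ be coprime to $d$, and argue by induction on the Chern degree $k$. For $k\le2g$ we use \eqref{eq:rec}. For $k>2g$, Lemma \ref{lem:sl2} writes $a=\ff a_1+\kappa a_2$ with $a_1,a_2$ invariant. The identity \eqref{eq:master} for $\chi+1$ gives
\[
\langle T^-(a_1)\rangle_{\chi}=-\sum_{\omega\text{ inner}}W_\omega(a_1).
\]
Both $a_2$ and $T^-(a_1)-\ff a_1$ have Chern degree less than $k$, so $\langle a\rangle_\chi$ is determined. The identity \eqref{eq:master} for $\varphi=Ha$ then passes from $\chi-1$ to $\chi$, and so reaches all $(\chi,w)$. Finally \eqref{eq:psi} gives $\Psi_t$. \qed

\section{Del Pezzo surfaces, the graded ring, and low degrees}

\subsection{The initial values}
Let $S$ be del Pezzo and $\gcd(d,\chi)=1$. We finish the proof of Theorem \ref{thm:int} by computing $\nu_\beta$. Here $\Ext^2(F,F)=0$ for stable $F$, so the virtual class of $M_{\beta,\chi}$ is its fundamental class.

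Suppose that $|\beta|$ contains a nonsingular connected curve. Then $|\beta|=\BP^b$, and $\xi(\BF)$ is the pull-back of the hyperplane class. The fiber over a general curve $C$ is a Picard variety. On it, Grothendieck--Riemann--Roch gives $\theta(\BF)=-\frac12\int_C\zeta^2$, where $\zeta$ is the $H^1\otimes H^1$ component of the first Chern class of a Poincar\'e bundle. This is the class of the theta divisor. Hence $\Phi_\beta(\theta^g\xi^b)=g!$ and $\nu_\beta=1$.

Suppose that there is no such curve. A nonzero nef class on $S$ is base point free, except for $-K$ when $K^2=1$ \cite{Har}. So a nef class has a nonsingular connected member unless it is $k\ge2$ times the class of a conic. In that case $g=1-k<0$ and $\nu_\beta=0$.

If $\beta$ is not nef, there is a $(-1)$-curve $L$ with $\beta\cdot L<0$, and $\beta\ne[L]$ by assumption. Then $0<H\cdot L<d$. So there is an integer $k$ with $k<\chi(H\cdot L)/d<k+1$. For a stable sheaf $F$, comparison of slopes gives
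\[
\Hom(\CO_L(k),F)=0,\qquad \Ext^2(\CO_L(k),F)=\Hom(F,\CO_L(k-1))^\vee=0 .
\]
This contradicts $\chi(\CO_L(k),F)=-\beta\cdot L>0$. So $M_{\beta,\chi}$ is empty and $\nu_\beta=0$. \qed

\subsection{Proof of Theorem \ref{thm:ring}}
By Theorem \ref{thm:zhao}, the map $A_\beta\to\Gr^PH^*(M_{\beta,\chi})$ is a surjective homomorphism of bigraded algebras. By Verdier duality, the orthogonal complement of $P_{2g-k}$ under the Poincar\'e pairing is $P_{k-1}$; see \cite[Section 1]{Zhao}. Let $a$ be homogeneous of Chern degree $k$. It follows that $a$ maps to zero if and only if $\int(aa_1)(\overline\BF)=0$ for all $a_1$ of Chern degree at most $2g-k$. By Theorem \ref{thm:int}, this says that $a\in I_\beta$. Neither $\chi$ nor $H$ enters \eqref{eq:rec}. \qed

\subsection{Proof of Corollary \ref{cor:sharp}}
From now on $S=\BP^2$. We write $x_k,y_k,p_k\in A_\beta$ for $c_k(\one),c_k(H),c_k(\pt)$; these are $c_k(0),c_k(1),c_k(2)$ in \cite{KPS}. Thus $\theta=-x_2$ and $\xi=p_0$. Take
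\[
a=\theta^{g-d+2}\,y_2^{d-3}\,y_3\,\xi^{b-d+1},
\]
which has degree $N$ and Chern degree $2g+1$. In $(A_{\beta_1}\otimes A_{\beta_2})[z]$ we have $\theta(z)=\theta\otimes1+1\otimes\theta$. Since $g_1+g_2=g+1-d_1d_2$, only $\{d_1,d_2\}=\{1,d-1\}$ contributes, and the power of $\theta$ then supplies the whole Chern degree $2g_1+2g_2$. In the other factors we may therefore set all symbols of positive Chern degree to zero. This gives
\begin{equation}\label{eq:point}
E(z)=z^{-d_1d_2},\qquad y_k(z)=\frac{d_1(-d_2)^k+d_2d_1^k}{k!\,d^k}\,z^k .
\end{equation}
Theorem \ref{thm:int} now yields
\[
\int_{M_{d,\chi}}a(\overline\BF)=(-1)^d(g-d+2)!\binom{b-d+1}2\Big(\frac{d-1}{2d}\Big)^{d-3}\frac{(d-1)(d-2)}{6d^2}\saw{\frac\chi d}.
\]
The coefficient of $(\!(\chi/d)\!)$ is nonzero. \qed

\subsection{Numerical checks}
These checks are not needed for the proofs. On $A_\beta$ the operator $\ff$ kills $\xi$ and $p_1$. For $k\ge2$,
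\[
\ff c_k(\gamma)=\Big(\frac32-\frac1d\Big)c_{k-2}(\gamma H)+\frac{\xi\,c_{k-2}(\gamma)}{2d^2}-\frac12\sum_{j+l=k-2}\frac{j!\,l!}{(k-1)!}\int_S\gamma\,\bc_j\bc_l .
\]
On products we have
\[
\ff(a_1a_2)=a_1\ff a_2+a_2\ff a_1+\Res\int_SU\cdot\overline Va_1\cdot\overline Va_2,
\]
where $\overline V$ is the derivation with $\overline V\xi=0$ and $\overline Vc_k(\gamma)=\gamma z^{k-1}/(k-1)!-Hc_{k-1}(\gamma)/d$ for $k\geq1$.

For $d=2$ and $a=p_2\xi^3$ we get $\ff a=-\frac38\xi^5$. The right-hand side of \eqref{eq:key} is $-\frac14\cdot\frac14\binom42=-\frac38$, as it should be.

For $d=4$, the relations in \cite[Section 2.3.3]{KPS} show that
\[
\rho_1=x_4+\tfrac1{12}\theta y_2-\tfrac1{48}\theta^2\xi,\qquad
\rho_2=y_3-\tfrac78x_3\xi+\tfrac38\theta p_1
\]
vanish in $\Gr^PH^*(M_{4,1})$. The recursion gives
\[
\Phi_\beta(\rho_1\theta\xi^{13})=\tfrac9{16}+\tfrac1{12}\cdot\big(-\tfrac{21}4\big)-\tfrac1{48}\cdot6=0,
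\]
with no contribution from the quadratic term. The element $\rho_2^2\xi^{11}$ tests that term. Set $\xi=1$ and $v=\frac14y_2+\frac5{16}\theta$. Then $\ff\rho_2=0$ and
\[
\ff(\rho_2^2)=\tfrac{147}{32}x_4-\tfrac{21}2y_4+6p_4+\tfrac{63}{32}p_1x_3-\tfrac94p_1y_3-\tfrac9{16}\theta p_1^2-\tfrac{21}{32}\theta p_2+v^2+\tfrac74vy_2-2vp_2 .
\]
The values of $\ff^{\,2}$ on these terms are
\[
\renewcommand{\arraystretch}{1.4}
\begin{array}{c|c|c|c|c|c|c|c|c|c}
x_4&y_4&p_4&p_1x_3&p_1y_3&\theta p_1^2&\theta p_2&v^2&vy_2&vp_2\\ \hline
\frac98&\frac{213}{256}&\frac{419}{3072}&0&-\frac3{32}&\frac14&-\frac{15}8&\frac{171}{512}&-\frac9{128}&\frac{13}{512}
\end{array}
\]
So $\ff^{\,3}(\rho_2^2)=-\frac{165}{128}$, and the first term of \eqref{eq:rec} is $-\frac{55}{256}$. In the quadratic term, only $j=1$ and $\{d_1,d_2\}=\{1,3\}$ contribute. By \eqref{eq:point}, that term equals
\[
-\frac14\cdot\frac13\cdot2\cdot(-1)^3\cdot\frac6{256}\binom{11}2=\frac{55}{256}.
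\]
The two terms cancel, in agreement with the relation found in \cite{KPS}.

\end{document}
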